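\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,fullpage}

\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{introcor}[introthm]{Corollary}
\newtheorem{introproblem}[introthm]{Problem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\bG}{\mathbf G}
\newcommand{\bH}{\mathbf H}
\newcommand{\bL}{\mathbf L}
\newcommand{\bP}{\mathbf P}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\bR}{\mathbf R}
\newcommand{\bU}{\mathbf U}
\newcommand{\bX}{\mathbf X}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\fp}{\mathfrak p}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\GL}{\operatorname{GL}}
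\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Gal}{\operatorname{Gal}}

\begin{document}

\title{Superrigidity of cocycles over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a cocycle superrigidity theorem for higher rank arithmetic groups in which the measure space is replaced by the generic point of an algebraic action. By the same method we prove the analogue of the Grothendieck--Katz $p$-curvature conjecture for all finitely generated Zariski dense subgroups of semisimple groups over $\bar\Q$. We give applications to algebraic hulls, birational actions and automorphic forms.
\end{abstract}
\maketitle

\section{Introduction}

Let $k$ be either $\bar\Q$ or $\C$. Fix a connected semisimple matrix group $\bG$ defined over $\bar\Q$ and a finitely generated Zariski dense subgroup $\Gamma<\bG(\bar\Q)$. Let $\bX$ be an irreducible $\bG$-variety over $k$. Then $\Gamma$ acts on the field $K=k(\bX)$ by $(\gamma f)(x)=f(\gamma^{-1}x)$.

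Aizenbud and Bader \cite{AB} placed actions on function fields and ergodic actions in a common framework, that of zero dimensional schemes, and described the equivariant morphisms from such schemes to varieties. On the ergodic side these morphisms are a tool for proving superrigidity \cite{BF}, and a central result there is Zimmer's superrigidity theorem for cocycles \cite{Zim}. The purpose of this paper is to supply its counterpart on the side of function fields.

Let $\bH$ be a linear algebraic group over $k$. A \emph{cocycle} is a map $c:\Gamma\to\bH(K)$ such that $c(\gamma\delta)=c(\gamma)\,\gamma(c(\delta))$. It is a \emph{coboundary} if $c(\gamma)=\beta\,\gamma(\beta)^{-1}$ for some $\beta\in\bH(K)$. For $\bH=\GL_N$ a cocycle is the same as a semilinear action of $\Gamma$ on $K^N$, or a consistent system of linear difference equations indexed by $\Gamma$.

Algebraic groups provide examples. If a linear algebraic group $\bG'$ acts on $\bX$, a \emph{rational cocycle} of $\bG'$ is a morphism
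\[ \bar c:\{(g,x)\in\bG'\times\bX \mid x\in\bU,\ g^{-1}x\in\bU\}\to\bH, \]
for some dense open $\bU\subseteq\bX$, such that $\bar c(gh,x)=\bar c(g,x)\,\bar c(h,g^{-1}x)$ whenever both sides are defined. If $\Gamma$ acts on $\bX$ through a homomorphism to $\bG'$ and $c(\gamma)=\bar c(\gamma,\cdot)$, we say that $c$ \emph{extends to} $\bG'$.

\begin{introproblem}
Determine which cocycles extend to algebraic groups.
\end{introproblem}

We call $\Gamma$ a \emph{higher rank arithmetic group} in the following situation. The group $\bG$ is the restriction of scalars to $\Q$ of a simply connected absolutely almost simple group $\bG_0$ over a number field $F$. The group $\Gamma<\bG_0(F)$ is $\Sigma$-arithmetic, where $\Sigma$ is a finite set of places containing the infinite ones, and $\sum_{v\in\Sigma}\operatorname{rank}_{F_v}\bG_0\ge2$. Our main result is that for these groups every cocycle extends.

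\begin{introthm}\label{thm:SR}
Let $k=\C$ and let $\Gamma$ be a higher rank arithmetic group. For every $\bX$, every $\bH$ and every cocycle $c:\Gamma\to\bH(K)$ there is a finite quotient $\Phi$ of $\Gamma$ such that $c$ extends to $\bG\times\Phi$.
\end{introthm}

Here $\Gamma$ is embedded diagonally and $\Phi$ acts trivially on $\bX$. We assume no bound on dimensions, no property (T) and no congruence subgroup property. We also assume no invariant measure, so the theorem covers flag varieties, to which Zimmer's theorem does not apply. For homogeneous $\bX$ it gives a complete classification. Denote by $\widehat\Gamma$ the profinite completion of $\Gamma$.

\begin{introcor}\label{cor:hom}
In the setting of Theorem~\ref{thm:SR}, let $\bX=\bG/\bP$, where $\bP$ is any closed subgroup. The category of finite dimensional semilinear representations of $\Gamma$ over $K$ is equivalent to the category of finite dimensional representations of the pro-algebraic group $\bP\times\widehat\Gamma$.
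\end{introcor}

Nothing like this holds for a free group, since the values of a cocycle on free generators are arbitrary. For general $\Gamma$ we give an arithmetic criterion instead. All the data can be reduced modulo almost every prime $\fp$, see \S\ref{sec:red}. The congruence subgroup $\Gamma(\fp)$ acts trivially on the reduced field $K_\fp$, so the reduced cocycle restricts to a homomorphism
\[ \psi_\fp:\Gamma(\fp)\to\bH(K_\fp). \]
We call it the \emph{$\fp$-curvature} of $c$.

\begin{introthm}\label{thm:GK}
Let $k=\bar\Q$ and let $\Gamma$ be any finitely generated Zariski dense subgroup of $\bG(\bar\Q)$. A cocycle $c:\Gamma\to\bH(K)$ extends to $\bG$ if and only if $\psi_\fp$ is trivial for almost all $\fp$.

In particular, for $\bX=\bG$, a cocycle is a coboundary if and only if it is a coboundary modulo almost every prime.
\end{introthm}

This is the analogue of Grothendieck's $p$-curvature conjecture. The analogue of Katz's description of the Galois group by curvatures \cite{Katz} is Corollary~\ref{cor:Katz} below. For cyclic subgroups of $\mathbb G_m$, that is for $q$-difference equations, such statements are due to Di Vizio \cite{DV}, see also \cite{DVH}. For $\Z<\mathbb G_a$ they are false \cite[p.~58]{vdPS}. We do not know of an earlier result of this kind for Zariski dense subgroups of semisimple groups.

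The closest precedents of Theorem~\ref{thm:SR} that we know are the work of Rovinsky \cite{Rov} on semilinear representations of the full group $\PGL_{n+1}(k)$, and the theorem of Sch\"afke and Singer \cite{SS} on two commuting operators in one variable. Birational actions of higher rank lattices have been studied on surfaces \cite{Can,Zhao} and in dimension at most the rank \cite{CX}. Theorem~\ref{thm:SR} gives a rigidity statement in every dimension, for actions of triangular form (Corollary~\ref{cor:tower}). Our method does need the action on $\bX$ to be algebraic. It does not cover, for instance, cocycles over the monomial action of $\SL_n(\Z)$ on a torus.

To prove the two theorems we bound the number and the order of the poles of $c(\gamma)$, independently of $\gamma$. Both bounds are obtained modulo $\fp$, where the group becomes finite, with constants that do not depend on $\fp$. The idea of encoding poles by a commensurated set comes from Cantat and Cornulier \cite{CC}. The idea of splitting a finite cover along a small cut, which replaces property (T) here, goes back to Scott \cite{Scott} and Lackenby \cite{Lac}. The bound on the order of poles is a fixed point theorem for a building that is not locally finite. For lattices in Lie groups such theorems can be approached by harmonic maps \cite{GS,BDM}; we use an elementary truncation instead.

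In \S\ref{sec:lat} we show that the two bounds suffice to extend a cocycle, and in \S\ref{sec:red} we establish them. Theorems~\ref{thm:SR} and~\ref{thm:GK} are proved in \S\ref{sec:proofs}, together with Corollary~\ref{cor:hom}. In \S\ref{sec:hull} we compute the canonical geometrization of \cite{AB} for a cocycle. Applications to birational actions and automorphic forms are in \S\ref{sec:app}.

\section{Lattices}\label{sec:lat}

From now on the word lattice refers to modules.

\subsection{Lattices over a valuation ring}

Let $L$ be a field of any characteristic with a discrete valuation $\nu$, valuation ring $\cO$ and uniformizer $t$. A \emph{lattice} is a finitely generated $\cO$-submodule of $L^N$ that spans it. Lattices form a metric space under
\[ d(\Lambda,\Lambda')=\min\{r\ge0\mid t^r\Lambda\subseteq\Lambda'\subseteq t^{-r}\Lambda\}. \]
A bijection of $L^N$ which is semilinear over an automorphism of $(L,\nu)$ acts on this space isometrically. A group of such bijections with a bounded orbit fixes a lattice, namely the sum of the lattices in that orbit. The next lemma says that a fixed lattice can always be found nearby.

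\begin{lemma}\label{lem:trunc}
Let $\Delta$ be a group of such bijections, generated by a set $S$. Let $\Lambda_0$ be a lattice and $r$ an integer with $d(\Lambda_0,s\Lambda_0)\le r$ for all $s\in S$. If $\Delta$ fixes a lattice, then it fixes one at distance at most $(N-1)r$ from $\Lambda_0$. Consequently
\[ d(\Lambda_0,\delta\Lambda_0)\le2(N-1)r\quad\text{for all }\delta\in\Delta. \]
\end{lemma}

\begin{proof}
We may assume $S=S^{-1}$. Let $\Lambda$ be fixed. Choose a basis $e_1,\dots,e_N$ of $\Lambda_0$ and integers $a_1\le\dots\le a_N$ such that the vectors $t^{a_i}e_i$ form a basis of $\Lambda$. For $s\in S$ write $s(e_j)=\sum_im_{ij}e_i$. The inclusions $s\Lambda\subseteq\Lambda$ and $s\Lambda_0\subseteq t^{-r}\Lambda_0$ give
\[ \nu(m_{ij})\ge\max(a_i-a_j,-r). \]
Define $b_1=0$ and $b_{i+1}=b_i+\min(a_{i+1}-a_i,r)$. If $i\ge j$ then $b_i-b_j\le a_i-a_j$. If $i<j$, then either none of the gaps between $i$ and $j$ was shortened and $b_i-b_j=a_i-a_j$, or one of them was and $b_i-b_j\le-r$. In all cases $\nu(m_{ij})\ge b_i-b_j$. Hence every $s\in S$ maps the lattice with basis $t^{b_i}e_i$ into itself. This lattice is therefore fixed, and $0\le b_i\le(N-1)r$.
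\end{proof}

\subsection{Lattices over a projective variety}\label{ssec:proj}

We return to the setting of the introduction. The theorems depend only on the equivariant birational class of $\bX$. By Sumihiro's theorem \cite{Sum} and normalization, we assume until the end of \S\ref{ssec:GK} that $\bX\subseteq\mathbb P^n$ is normal and projective, and that $\bG$ acts through a linear representation $\bG\to\GL_{n+1}$. Finite index subgroups of $\Gamma$ are Zariski dense in $\bG$, and the stabilizer of a prime divisor is closed. So a prime divisor is either $\bG$-invariant, or has an infinite $\Gamma$-orbit and a stabilizer in $\Gamma$ that is not Zariski dense.

Fix an embedding $\bH\subseteq\GL_N$ and a cocycle $c$. Let $W=K^N$, with the action $\gamma\cdot w=c(\gamma)\gamma(w)$. For a prime divisor $D$ with local ring $\cO_D$ and for $M\in\GL_N(K)$ put
\[ |M|_D=d(\cO_D^N,M\cO_D^N),\qquad n(M)=\#\{D\mid |M|_D>0\}. \]
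Thus $|M|_D$ is the highest order of a pole along $D$ of an entry of $M$ or $M^{-1}$.

Let $\Omega$ be the set of pairs $(D,\Lambda)$, where $D$ is a prime divisor and $\Lambda$ is an $\cO_D$-lattice in $W$. Let $\Omega_0$ be the set of the pairs $(D,\cO_D^N)$. The group $\Gamma$ acts on $\Omega$. Since $\gamma\cdot\cO_D^N=c(\gamma)\cO_{\gamma D}^N$, we have
\begin{equation}\label{eq:comm}
\|\gamma1_{\Omega_0}-1_{\Omega_0}\|_2^2=2\,n(c(\gamma)).
\end{equation}
In particular $\Gamma$ acts isometrically on the real affine Hilbert space $1_{\Omega_0}+\ell^2(\Omega)$.

Let $K_m$ be the space of rational sections of $\cO_\bX(m)$. We view them as homogeneous rational functions of degree $m$ on the cone over $\bX$. Then $\Gamma$ acts on $W(m)=W\otimes_KK_m$.

\begin{prop}\label{prop:V}
Assume that
\begin{itemize}
\item[(a)] $n(c(\gamma))$ is bounded on $\Gamma$, and
\item[(b)] for every $\bG$-invariant prime divisor $D$, $|c(\gamma)|_D$ is bounded on $\Gamma$.
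\end{itemize}
Then for large $m$ the space $W(m)$ is spanned over $K$ by a finite dimensional $\Gamma$-invariant $k$-subspace $V$.
\end{prop}

\begin{proof}
By (a) and \eqref{eq:comm} the orbit of $1_{\Omega_0}$ is bounded, so its circumcenter $f$ is fixed by $\Gamma$. The set $\Omega_1=\{f>1/2\}$ is invariant and differs from $\Omega_0$ by a finite set. The divisors $D$ over which $\Omega_1$ does not have exactly one point form a finite invariant set, so each of them is $\bG$-invariant. For such $D$, (b) provides a $\Gamma$-fixed $\cO_D$-lattice $\Lambda_D$. For every other $D$ let $(D,\Lambda_D)$ be the point of $\Omega_1$ over $D$. We get a family of lattices such that $\gamma\cdot\Lambda_D=\Lambda_{\gamma D}$, and $\Lambda_D=\cO_D^N$ for all but finitely many $D$.

Let $V$ consist of the elements of $W(m)$ that lie in $\Lambda_D\otimes\cO_\bX(m)_D$ for every $D$. This space is $\Gamma$-invariant. For some effective divisor $Z$, independent of $m$,
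\[ H^0(\bX,\cO_\bX(m)(-Z))^N\subseteq V\subseteq H^0(\bX,\cO_\bX(m)(Z))^N. \]
The right hand side is finite dimensional, and the left hand side spans $W(m)$ for large $m$.
\end{proof}

\begin{lemma}\label{lem:extend}
Let $V\subseteq W(m)$ be a finite dimensional invariant $k$-subspace that spans $W(m)$, and let $\rho:\Gamma\to\GL(V)$ be the resulting representation. Let $\bG'\to\bG$ be a homomorphism of linear algebraic groups, and let $\Gamma\to\bG'$ be a lift with Zariski dense image. If $\rho$ extends to a representation of $\bG'$, then $c$ extends to $\bG'$.
\end{lemma}

\begin{proof}
Let $B$ be the matrix with $N$ rows whose columns form a basis of $V$. Let $\bU\subseteq\bX$ be the dense open set on which $B$ is regular and of rank $N$. By the definition of $\rho$,
\[ c(\gamma)(x)\,B(\gamma^{-1}x)=B(x)\rho(\gamma). \]
So $B(g^{-1}x)$ and $B(x)\rho(g)$ have the same row space when $g\in\Gamma$ and $x,g^{-1}x\in\bU$. By density the same holds for $g\in\bG'$. Hence there is a unique invertible matrix $\bar c(g,x)$ with
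\[ \bar c(g,x)\,B(g^{-1}x)=B(x)\rho(g). \]
It is homogeneous of degree zero in $x$, and it is regular by Cramer's rule. Uniqueness gives the cocycle identity and $\bar c(\gamma,\cdot)=c(\gamma)$. By density again, $\bar c$ takes values in $\bH$.
\end{proof}

\section{Reduction modulo primes}\label{sec:red}

\subsection{Curvature}

Fix a finite generating set $S$ of $\Gamma$. Choose a finitely generated subring $A\subseteq k$ over which $\bG$, $\bH$, $\bX$ and the representation $\bG\to\GL_{n+1}$ are defined, such that $\Gamma<\bG(A)$ and the geometric fibers of $\bX$ are normal and integral. A \emph{prime} is a ring homomorphism $\fp:A\to\bar\F_p$. A statement holds for \emph{almost all} primes if it holds for all those that do not kill a fixed nonzero element of $A$. Given a larger finitely generated ring $A'$ and $0\ne a\in A'$, almost every prime of $A$ extends to a prime of $A'$ that does not kill $a$. We therefore enlarge $A$ whenever convenient.

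Let $\bX_\fp$ be the fiber at $\fp$ and $K_\fp$ its function field. Consider the quotients of forms of equal degree over $A$ whose denominator does not vanish identically on any fiber. They form a $\Gamma$-invariant subring of $K$, which maps equivariantly to every $K_\fp$. After enlarging $A$, this subring contains the entries of $c(s)^{\pm1}$ for $s\in S$, and hence those of every $c(\gamma)$. We obtain cocycles $c_\fp:\Gamma\to\GL_N(K_\fp)$. The kernel $\Gamma(\fp)$ of $\Gamma\to\bG(\bar\F_p)$ has finite index and acts trivially on $K_\fp$. The curvature $\psi_\fp$ is the restriction of $c_\fp$ to it.

The definitions of $|M|_D$, $n(M)$ and $\Omega$, and formula \eqref{eq:comm}, apply equally to $\bX_\fp$. We use the following standard facts on spreading out. Any given finite set of distinct prime divisors of $\bX$ reduces, for almost all $\fp$, to a set of distinct prime divisors of $\bX_\fp$. This is compatible with the action of any given finite subset of $\Gamma$, and with taking the divisor of any given nonzero function. In particular, for \emph{fixed} $\gamma$ and $D$,
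\begin{equation}\label{eq:spread}
n(c_\fp(\gamma))=n(c(\gamma))\quad\text{and}\quad|c_\fp(\gamma)|_{D_\fp}=|c(\gamma)|_D\qquad\text{for almost all }\fp.
\end{equation}
The excluded primes depend on $\gamma$. This is why we need bounds that are uniform in $\fp$.

\begin{thm}[Salehi Golsefidy--Varj\'u {\cite[Theorem 1]{SGV}}]\label{thm:gap}
There is $\varepsilon>0$ with the following property. For almost all $\fp$, in every unitary representation of $\Gamma/\Gamma(\fp)$, every vector $v$ orthogonal to the invariant vectors satisfies $\max_{s\in S}\|sv-v\|\ge\varepsilon\|v\|$.
\end{thm}

The cited theorem concerns the reductions modulo $p$ of a finitely generated subgroup of $\GL_q(\Q)$ whose Zariski closure has a perfect identity component. To apply it, embed $\Gamma$ in some $\GL_q(\Q)$ by restriction of scalars. The closure lies in a product of Galois conjugates of $\bG$ and surjects onto each of them, so its radical is trivial. The group $\Gamma/\Gamma(\fp)$ is a quotient of the reduction of $\Gamma$ modulo $p$.

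\subsection{The order of the poles}

\begin{prop}\label{prop:order}
If $\psi_\fp$ has finite image for almost all $\fp$, then condition {\rm(b)} of Proposition~\ref{prop:V} holds.
\end{prop}

\begin{proof}
Let $D$ be invariant and put $r=\max_{s\in S}|c(s)|_D$. Given $\gamma$, choose $\fp$ such that $\psi_\fp$ has finite image, $D_\fp$ is an invariant prime divisor, and \eqref{eq:spread} holds for $\gamma$ and for the elements of $S$. Then $\Gamma$ acts on $K_\fp^N$ through a finite group, so it fixes an $\cO_{D_\fp}$-lattice. By Lemma~\ref{lem:trunc}, $|c(\gamma)|_D=|c_\fp(\gamma)|_{D_\fp}\le2(N-1)r$.
\end{proof}

\subsection{The number of the poles}

We verify condition (a) in two situations.

\begin{prop}\label{prop:number1}
If $\psi_\fp$ is trivial for almost all $\fp$, then condition {\rm(a)} of Proposition~\ref{prop:V} holds.
\end{prop}

\begin{proof}
Given $\gamma$, choose $\fp$ such that $\psi_\fp$ is trivial, Theorem~\ref{thm:gap} applies, and \eqref{eq:spread} holds for $\gamma$ and for the elements of $S$. Form the sets $\Omega_0\subseteq\Omega$ for $c_\fp$. The group $\Gamma$ acts on $\Omega$ through $\Gamma/\Gamma(\fp)$. Let $f$ be the average of the orbit of $1_{\Omega_0}$ and put $v=1_{\Omega_0}-f\in\ell^2(\Omega)$. The average of the orbit of $v$ is zero, so $v$ is orthogonal to the invariant vectors. By \eqref{eq:comm},
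\[ 2\,n(c(\gamma))=\|\gamma v-v\|^2\le4\|v\|^2\le4\varepsilon^{-2}\max_{s\in S}\|sv-v\|^2=8\varepsilon^{-2}\max_{s\in S}n(c(s)).\qedhere \]
\end{proof}

In the second situation we assume nothing about the cocycle.

\begin{defn}
We say that $\Gamma$ is \emph{unsplittable} if the following holds. Whenever a finite index subgroup of $\Gamma$ acts without inversions on a tree, and no edge stabilizer is Zariski dense in $\bG$, it fixes a vertex.
\end{defn}

\begin{prop}\label{prop:number2}
If $\Gamma$ is finitely presented and unsplittable, then condition {\rm(a)} of Proposition~\ref{prop:V} holds for every cocycle.
\end{prop}

\begin{proof}
Fix a finite presentation on $S$, with relators of length at most $\ell$. Consider the labelled graph whose vertices are the prime divisors of $\bX$, with an edge labelled $s$ from $D$ to $sD$ for every $s\in S$. Call this edge \emph{bad} if $s\cdot\cO_D^N\ne\cO_{sD}^N$. The number of bad edges is $b=\sum_{s\in S}n(c(s))$. Fix an integer $R\ge\max(\ell,2b/\varepsilon^2)$. Let $\cN$ be the finite set of vertices at distance at most $R$ from an endpoint of a bad edge.

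Define in the same way a graph, its bad edges and a set $\cN_\fp$ for $c_\fp$. For almost all $\fp$, reduction is injective on $\cN$ together with its neighbors, and it matches the bad edges. It then identifies the labelled graphs spanned by $\cN$ and $\cN_\fp$. Fix such a $\fp$ to which Theorem~\ref{thm:gap} applies. We claim that for every $\gamma\in\Gamma$ and every prime divisor $D$ of $\bX_\fp$,
\begin{equation}\label{eq:claim}
D\notin\cN_\fp\ \text{ and }\ \gamma D\notin\cN_\fp\quad\Longrightarrow\quad\gamma\cdot\cO_D^N=\cO_{\gamma D}^N.
\end{equation}
The claim gives $n(c_\fp(\gamma))\le2|\cN|$, and the proposition then follows from \eqref{eq:spread}.

Let $\cD$ be the orbit of a divisor $D\notin\cN_\fp$. It is finite. If it has no bad edge, \eqref{eq:claim} is clear, so assume that it has one. A $\bG$-invariant divisor in $\cN$ reduces to an orbit consisting of a single point of $\cN_\fp$. So every vertex in $\cD\cap\cN_\fp$ is the reduction of a divisor that is not invariant. A loop with vertices in $\cD\cap\cN_\fp$ lifts to a loop in $\cN$, so its label stabilizes such a divisor. Therefore:
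\begin{itemize}
\item[$(*)$] the loops at a base point of a connected subgraph with vertices in $\cD\cap\cN_\fp$ represent a subgroup of $\Gamma$ that is not Zariski dense.
\end{itemize}

Let $Y$ be the cover of the presentation complex associated with the $\Gamma$-set $\cD$. Its $1$-skeleton is the graph on $\cD$, and $\pi_1(Y)$ is a finite index subgroup of $\Gamma$. Let $Y'$ be the subcomplex obtained by removing the open bad edges and the open $2$-cells whose boundary runs through a bad edge. Let $Y''$ be the union of the closures of the removed cells. Then $Y=Y'\cup Y''$, and the vertices of $Y''$ lie in $\cN_\fp$ because $R\ge\ell$.

Let $T$ be the vertex set of a component of $Y'$ and suppose that $|T|\le|\cD|/2$. All edges leaving $T$ are bad. Applying Theorem~\ref{thm:gap} to $1_T-|T|/|\cD|\in\ell^2(\cD)$ we get $\varepsilon^2|T|/2\le b$, so $|T|\le R$. As $Y$ is connected, $T$ contains an endpoint of a bad edge. Hence $T\subseteq\cN_\fp$. It follows that at most one component of $Y'$ has a vertex outside $\cN_\fp$.

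Now pass to the universal cover of $Y$. Form a bipartite graph whose vertices are the components of the preimages of $Y'$ and of $Y''$, and whose edges are the components of the preimage of $Y'\cap Y''$. By the Mayer--Vietoris sequence this graph is a tree. The group $\pi_1(Y)$ acts on it. The stabilizers are conjugate to the images of the fundamental groups of the components of $Y'$, $Y''$ and $Y'\cap Y''$. By $(*)$ no edge stabilizer is Zariski dense, so there is a fixed vertex. Thus some component $Z$ of $Y'$ or of $Y''$ has the property that $\pi_1(Z)\to\pi_1(Y)$ is onto.

Since $\pi_1(Y)$ is Zariski dense, $(*)$ shows that $Z$ has a vertex outside $\cN_\fp$. So $Z$ is a component of $Y'$, and it contains $\cD\setminus\cN_\fp$. By the surjectivity, every path in $Y$ with endpoints in $Z$ is homotopic, relative to its endpoints, to a path in $Z$. Under the hypothesis of \eqref{eq:claim}, $\gamma$ is therefore represented by a path from $D$ to $\gamma D$ with no bad edge. This proves the claim.
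\end{proof}

\section{Proof of the main results}\label{sec:proofs}

\subsection{Proof of Theorem~\ref{thm:SR}}

A higher rank arithmetic group is finitely presented \cite{BS}. Its finite index subgroups are again higher rank arithmetic groups, and they have finite abelianization \cite{Mar}. We use the following two theorems.

\begin{thm}[Margulis {\cite[Chapter VIII, Theorems B and C]{Mar}}]\label{thm:Mar}
Let $\Gamma$ be a higher rank arithmetic group.
\begin{enumerate}
\item Every finite dimensional representation of $\Gamma$ over a field of positive characteristic has finite image.
\item Every finite dimensional complex representation of $\Gamma$ extends to an algebraic representation of $\bG\times\Phi$, for some finite quotient $\Phi$ of $\Gamma$.
\end{enumerate}
\end{thm}

\begin{thm}[Shalom {\cite[Theorem 0.7 and \S2]{Sha}}]\label{thm:Sha}
Let $\Gamma$ be a higher rank arithmetic group, and assume that $\bG_0(F_v)$ is noncompact for at least two places $v\in\Sigma$. Suppose that $\Gamma$ acts without inversions on a tree, with no fixed vertex, no fixed end and no invariant line. Then on some invariant subtree the action is the restriction of a continuous action of $\bG_0(F_v)$, for some $v\in\Sigma$.
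\end{thm}

\begin{lemma}\label{lem:unsplit}
Higher rank arithmetic groups are unsplittable.
\end{lemma}

\begin{proof}
It is enough to consider actions of $\Gamma$ itself. If only one of the groups $\bG_0(F_v)$, $v\in\Sigma$, is noncompact, then it has rank at least two. In this case $\Gamma$ has property (T), so every action without inversions fixes a vertex.

Otherwise, consider an action with no fixed vertex. As $\Gamma$ is finitely generated, a fixed end or an invariant line would give a homomorphism of a finite index subgroup onto $\Z$. So Theorem~\ref{thm:Sha} applies. The subtree has an edge, and the place $v$ is finite because $\bG_0(F_v)$ is connected for infinite $v$. The stabilizer of this edge in $\bG_0(F_v)$ is open, so its stabilizer in $\Gamma$ contains a $(\Sigma\setminus\{v\})$-arithmetic subgroup. That subgroup is Zariski dense in $\bG$, since $\bG_0$ is isotropic at some place of $\Sigma\setminus\{v\}$.
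\end{proof}

We can now prove Theorem~\ref{thm:SR}. Condition (a) holds by Lemma~\ref{lem:unsplit} and Proposition~\ref{prop:number2}. Theorem~\ref{thm:Mar}(1), applied to $\Gamma(\fp)$, shows that $\psi_\fp$ has finite image. So condition (b) holds by Proposition~\ref{prop:order}. Let $V$ be given by Proposition~\ref{prop:V}. By Theorem~\ref{thm:Mar}(2) the representation of $\Gamma$ on $V$ extends to some $\bG\times\Phi$. The kernel of $\Gamma\to\Phi$ is dense in $\bG$, so $\Gamma$ is dense in $\bG\times\Phi$. Lemma~\ref{lem:extend} completes the proof. \qed

\subsection{Proof of Theorem~\ref{thm:GK}}\label{ssec:GK}

We need a substitute for Theorem~\ref{thm:Mar}(2). It rests on the following form of strong approximation.

\begin{thm}[Nori {\cite[\S5]{Nori}}]\label{thm:Nori}
Let $\Delta<\GL_q(\Q)$ be finitely generated, with Zariski closure $\bR$. For all large $p$, the reduction of $\Delta$ modulo $p$ contains every element of order $p$ of $\bR(\F_p)$.
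\end{thm}

\begin{lemma}\label{lem:const}
Let $\rho:\Gamma\to\GL(V)$ be a representation over $\bar\Q$. If the reduction of $\rho$ modulo $\fp$ is trivial on $\Gamma(\fp)$ for almost all $\fp$, then $\rho$ extends to $\bG$.
\end{lemma}

\begin{proof}
Identify $\Gamma$ with the graph of $\rho$. Let $\bG'$ be its closure in $\bG\times\GL(V)$ and let $\pi:\bG'\to\bG$ be the projection, which is onto. We have to show that $\ker\pi$ is trivial. Let $\bG^+<\bG'$ be the subgroup generated by the unipotent elements. It is closed. Unipotent elements lift along surjections of linear algebraic groups, and they generate $\bG$, so $\pi(\bG^+)=\bG$.

We claim that an element $z\in\ker\pi$ that lies in $\Gamma\bG^+$ is trivial. Write $z=\gamma u_1\cdots u_m$ with $u_i$ unipotent. Embed the subgroup $\Gamma$ of $\bG'$ in some $\GL_q(\Q)$ by restriction of scalars, and let $\bR$ be its closure. There is a surjection $\bR\to\bG'$ over $\bar\Q$ which is the identity on $\Gamma$. Lift the $u_i$ to unipotent elements of $\bR(F')$, for some number field $F'$. Let $p$ be a large prime that splits completely in $F'$, and let $\fp$ lie above $p$. The lifts reduce to elements of $\bR(\F_p)$ of order dividing $p$. By Theorem~\ref{thm:Nori}, $z$ is congruent modulo $\fp$ to some $\delta\in\Gamma$. Since $\pi(z)=1$ we have $\delta\in\Gamma(\fp)$, so $z\equiv\delta\equiv1$ by the hypothesis. This holds for infinitely many $p$, and so $z=1$.

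For $\gamma\in\Gamma$ choose $g\in\bG^+$ with $\pi(\gamma g)=1$. By the claim $\gamma g=1$. Thus $\Gamma\subseteq\bG^+$, and $\bG'=\bG^+$. The claim now shows that $\ker\pi$ is trivial.
\end{proof}

Assume that $\psi_\fp$ is trivial for almost all $\fp$. By Propositions~\ref{prop:order}, \ref{prop:number1} and~\ref{prop:V} we obtain $V\subseteq W(m)$, with a representation $\rho$. Let $B$ be as in the proof of Lemma~\ref{lem:extend}. For almost all $\fp$ the columns of $B$ remain linearly independent over $\bar\F_p$, and the identity $\gamma\cdot B=B\rho(\gamma)$ holds modulo $\fp$ for $\gamma\in S$, hence for all $\gamma$. The group $\Gamma(\fp)$ acts trivially on the reduction of $W(m)$, so the reduction of $\rho$ is trivial on it. By Lemmas~\ref{lem:const} and~\ref{lem:extend}, $c$ extends to $\bG$.

Conversely, let $c$ extend to a rational cocycle $\bar c$ of $\bG$. For almost all $\fp$, $\bar c$ reduces to a rational cocycle which agrees with $c_\fp$ on $S$, hence on $\Gamma$. Then $c_\fp(\gamma)$ depends only on the image of $\gamma$ in $\bG(\bar\F_p)$, so $\psi_\fp$ is trivial.

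Finally let $\bX=\bG$. A coboundary reduces to a coboundary for almost all $\fp$. If $c_\fp$ is a coboundary then $\psi_\fp$ is trivial. If this holds for almost all $\fp$ then $c$ extends to $\bG$, and it is a coboundary by formula \eqref{eq:beta} below. \qed

\subsection{Proof of Corollary~\ref{cor:hom}}

Suppose that $c$ extends to a group $\bG'$ that is transitive on $\bX$. Choose $x_0\in\bU$, with stabilizer $\bP'$. Then $\pi(p)=\bar c(p,x_0)$ is a homomorphism $\bP'\to\bH$, and $\beta(g)=\bar c(g,gx_0)$ is a rational map from $\bG'$ to $\bH$. The cocycle identity gives
\begin{equation}\label{eq:beta}
\beta(gp)=\beta(g)\pi(p),\qquad c(\gamma)(gx_0)=\beta(g)\,\beta(\gamma^{-1}g)^{-1}.
\end{equation}

Now let $\bG'=\bG\times\Phi$. To a representation $(\pi,E)$ of $\bP\times\Phi$ attach the $K$-space $I(E)$ of rational maps $f$ from $\bG'$ to $E$ with $f(gp)=\pi(p)^{-1}f(g)$ for all $p\in\bP\times\Phi$. These are the rational sections of a homogeneous vector bundle on $\bX$, and $\Gamma$ acts on them by left translation. The construction does not change when $\Phi$ is replaced by a larger quotient.

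By density, a $\Gamma$-invariant element of $I(E)$ is constant on $\bG'$, so $I(E)^\Gamma=E^{\bP\times\Phi}$. Applied to $\operatorname{Hom}(E_1,E_2)$, this shows that $I$ is fully faithful. Let $W=K^N$ be any semilinear representation. By Theorem~\ref{thm:SR} its cocycle has the form \eqref{eq:beta}, with $\bP'$ conjugate to $\bP\times\Phi$. After this conjugation, the map sending $w$ to $g\mapsto\beta(g)^{-1}w(gx_0)$ is an isomorphism $W\cong I(\C^N)$. So $I$ is an equivalence. \qed

\section{Geometrizations of cocycles}\label{sec:hull}

In this section $\bX$ is homogeneous, so that $K^\Gamma=k$. A cocycle defines a birational action of $\Gamma$ on $\bX\times\bH$, by
\[ \gamma(x,h)=(\gamma x,\ c(\gamma)(\gamma x)\,h). \]
It commutes with the right translations by $\bH(k)$. The generic points of $\bX\times\bH$ form a reduced zero dimensional scheme on which $\Gamma\times\bH(k)$ acts, and its only invariant functions are the constants. By \cite[\S4]{AB} this scheme is represented by a transitive $\bH$-variety. That is, there are a closed subgroup $\bL<\bH$ and a $\Gamma$-invariant, $\bH$-equivariant rational map
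\[ \phi:\bX\times\bH\dashrightarrow\bL\backslash\bH \]
through which every such map to an $\bH$-variety factors. The group $\bL$, defined up to conjugacy, is the \emph{algebraic hull} of $c$. Each of our two theorems computes it.

\begin{cor}
In the setting of Corollary~\ref{cor:hom}, the algebraic hull of every cocycle is a quotient of $\bP\times\Phi$, for some finite quotient $\Phi$ of $\Gamma$. In particular it is finite when $\bX=\bG$.
\end{cor}

\begin{proof}
By \eqref{eq:beta}, the map $(gx_0,h)\mapsto\pi(\bP')\beta(g)^{-1}h$ is well defined, $\Gamma$-invariant and $\bH$-equivariant. If $\phi'$ is any rational map with these properties, then $\phi'(gx_0,\beta(g)h)$ is unchanged when $g$ is multiplied on the left by an element of $\Gamma$. By density it does not depend on $g$, and so it depends only on $\pi(\bP')h$. Thus $\bL=\pi(\bP')$.
\end{proof}

Take now $\bH=\GL_N$. The fiber $\bQ$ of $\phi$ over the base coset is a $\Gamma$-invariant principal $\bL$-bundle over a dense open subset of $\bX$. Let $\Gal(c)$ be the $K$-subgroup of $\GL_N$ whose fiber over a general $x$ is $h\bL h^{-1}$, for $(x,h)\in\bQ$. This is the analogue of Katz's generic Galois group. As in \cite{Katz,DV}, the criterion for triviality yields a description of the whole group.

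\begin{cor}\label{cor:Katz}
Let $k=\bar\Q$ and $\bX=\bG$. Then $\Gal(c)$ is the smallest closed $K$-subgroup of $\GL_N$ whose reduction contains the image of $\psi_\fp$ for almost all $\fp$.
\end{cor}

\begin{proof}
First note that a $\Gamma$-invariant, $\bL$-equivariant rational map from $\bQ$ to an $\bL$-variety $\mathbf Z$, equivariantly embedded in a projective space, is constant. Indeed, it extends to a map from $\bX\times\GL_N$ to $\mathbf Z\times^{\bL}\GL_N$, and this map factors through $\phi$.

A finite intersection of subgroups commutes with reduction for almost all $\fp$, so by Noetherianity a smallest subgroup $\mathbf C$ as in the statement exists. The group $\Gamma(\fp)$ preserves $\bQ_\fp$ and acts trivially on $\bX_\fp$, so $\mathbf C\subseteq\Gal(c)$. For $\delta\in\Gamma(\fp)$ we have
\[ \psi_\fp(\gamma\delta\gamma^{-1})=c_\fp(\gamma)\,\gamma(\psi_\fp(\delta))\,c_\fp(\gamma)^{-1}. \]
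By minimality, $c(\gamma)\gamma(\mathbf C)c(\gamma)^{-1}=\mathbf C$ for every $\gamma$. Hence $(x,h)\mapsto h^{-1}\mathbf C_xh$ is a $\Gamma$-invariant map from $\bQ$ to the subgroups of $\bL$, equivariant for conjugation. These subgroups are determined by their equations of some bounded degree, so it may be viewed as a rational map to a Grassmannian. It is therefore constant, and its value is a normal subgroup $\mathbf N$ of $\bL$.

Let $E$ be a representation of $\bL$ with kernel $\mathbf N$. The rational sections of $\bQ\times^{\bL}E$ form a semilinear representation of $\Gamma$ on which $\mathbf C$ acts trivially. So its curvature is trivial for almost all $\fp$. By Theorem~\ref{thm:GK} it has an invariant basis, that is, there is a $\Gamma$-invariant, $\bL$-equivariant rational map $\bQ\dashrightarrow\GL(E)$. This map is constant, so $\bL$ acts trivially on $E$. Thus $\mathbf N=\bL$ and $\mathbf C=\Gal(c)$.
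\end{proof}

\section{Birational actions and automorphic forms}\label{sec:app}

In this section $k=\C$ and $\Gamma$ is a higher rank arithmetic group. Since $\bX$ is arbitrary in Theorem~\ref{thm:SR}, the theorem can be iterated. Call a birational transformation of $\mathbb P^{n_1}\times\dots\times\mathbb P^{n_m}$ \emph{triangular} if it has the form
\[ (x_1,\dots,x_m)\mapsto\big(g_1x_1,\ g_2(x_1)x_2,\ \dots,\ g_m(x_1,\dots,x_{m-1})x_m\big), \]
where $g_i$ is a rational map to $\PGL_{n_i+1}$. When all $n_i=1$, these transformations form the de Jonqui\`eres subgroup of the Cremona group in $m$ variables.

\begin{cor}\label{cor:tower}
Every action of $\Gamma$ by triangular transformations is, on a finite index subgroup, birationally conjugate to the restriction of an algebraic action of $\bG$.
\end{cor}

\begin{proof}
We use induction on $m$. After passing to a finite index subgroup, the product of the first $m-1$ factors is equivariantly birational to a $\bG$-variety $\bX$. The action on $\bX\times\mathbb P^{n_m}$ is given by a cocycle with values in $\PGL_{n_m+1}(K)$. By Theorem~\ref{thm:SR} it agrees, on a smaller finite index subgroup, with a birational action of the algebraic group $\bG$. By Weil's theorem \cite{Weil}, such an action is regular on some birational model.
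\end{proof}

Next let $\bX=\bG/\bP$, and let $\mathcal U\subseteq\bX(\C)$ be a nonempty connected $\Gamma$-invariant subset that is open in the classical topology. The main example is a Hermitian symmetric domain inside its compact dual. By a \emph{meromorphic automorphic form} we mean a meromorphic section over $\mathcal U$ of a homogeneous vector bundle, invariant under a finite index subgroup of $\Gamma$.

\begin{cor}
Let $f$ be a meromorphic function on $\mathcal U$. Its $\Gamma$-translates span a finite dimensional space over $K$ if and only if $f=\langle\omega,\sigma\rangle$, where $\omega$ is a meromorphic automorphic form and $\sigma$ is a rational section of the dual bundle.
\end{cor}

\begin{proof}
Suppose that the span $W$ is finite dimensional. By the proof of Corollary~\ref{cor:hom}, it is the space of rational sections of a homogeneous bundle $\mathcal E$, equivariantly for a finite index subgroup. The inclusion of $W$ in the field of meromorphic functions is $K$-linear and equivariant. So it is given by pairing with an invariant meromorphic section $\omega$ of $\mathcal E^*$. Conversely, for fixed $\omega$ the functions $\langle\omega,\sigma\rangle$ form a finite dimensional $K$-space that is invariant under a finite index subgroup.
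\end{proof}

For $\SL_2(\Z)$ there are many functions that are modular only up to rational errors. The errors are the rational period functions of Knopp \cite{Knopp}. In higher genus there are only trivial examples.

\begin{cor}
Let $g\ge2$, let $\Gamma$ have finite index in $\operatorname{Sp}_{2g}(\Z)$ and let $m\in\Z$. Let $f$ be a meromorphic function on the Siegel upper half space such that $f|_m\gamma-f$ is rational for all $\gamma\in\Gamma$. Then $f$ is the sum of a meromorphic modular form of weight $m$ for $\Gamma$ and a rational function.
\end{cor}

\begin{proof}
Let $\bP$ be the Siegel parabolic subgroup and $\chi$ the character of $\bP$ corresponding to the weight $m$. The errors define a class in $H^1(\Gamma,I(\chi))$, that is an extension of semilinear representations of $K$ by $I(\chi)$. By Corollary~\ref{cor:hom} it comes from an extension of the trivial representation of $\bP\times\widehat\Gamma$ by $\chi$. Such extensions are classified by $\operatorname{Hom}_{\GL_g}(\mathfrak u,\chi)$, where $\mathfrak u$ is the Lie algebra of the unipotent radical of $\bP$. This space is zero, because $\mathfrak u$ is an irreducible representation of $\GL_g$ of dimension $g(g+1)/2>1$. Hence there is a rational function $r$ with $f|_m\gamma-f=r|_m\gamma-r$ for all $\gamma$, and $f-r$ is modular.
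\end{proof}

\end{document}
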